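\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[all,cmtip]{xy}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{leftmargin=.7cm,label=\roman*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\THR}{THR}
\DeclareMathOperator{\TCR}{TCR}
\DeclareMathOperator{\tc}{tc}
\DeclareMathOperator{\Lt}{L}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\nat}{nat}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Pair}{Pair}
\DeclareMathOperator{\Nor}{Nor}
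\DeclareMathOperator{\Met}{Met}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\eq}{eq}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spf}{\mathrm{Sp}^{f}}
\newcommand{\Cyc}{\mathrm{Cyc}^{\phi}}
\newcommand{\Catx}{\mathrm{Cat}^{ex}}
\newcommand{\Cath}{\mathrm{Cat}^{h}}
\newcommand{\Catp}{\mathrm{Cat}^{p}}
\newcommand{\Catw}{\mathrm{Cat}^{w}}
\newcommand{\Lin}{\mathrm{Lin}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}

\begin{document}
\begin{center}\LARGE{On the universal property of the geometric fixed-points of real topological Hochschild homology}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that the geometric fixed-points of real topological Hochschild homology, with their residual cyclotomic structure, form the universal localising invariant of Poincar\'e $\infty$-categories which vanishes on quadratic Poincar\'e structures. We then classify the spectrum-valued invariants of this kind which preserve filtered colimits. Each of them is given by the equaliser formula of Dotto, Moi and Patchkoria, with uniquely determined coefficients. With coefficients in the sphere one obtains normal L-theory. This last statement is a conjecture of Nikolaus, of which Harpaz, Nikolaus and Shah have announced a proof, and here it follows from the Yoneda lemma.
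\end{abstract}

\section*{Introduction}

Trace methods approximate algebraic K-theory by invariants which are built from tensor products, and which can therefore be computed. In hermitian K-theory there is a part of the theory on which this approximation is expected to be exact. The Grothendieck-Witt and L-spectra of \cite{I,II} depend on a stable $\infty$-category $\C$ and on a Poincar\'e structure $Q$, which prescribes the kind of forms under consideration. Among the Poincar\'e structures with a given duality there is an initial one, the quadratic structure $Q^q$, and normal L-theory is the cofibre
\[
\Lt^n(\C,Q)=\cof\big(\Lt(\C,Q^q)\longrightarrow \Lt(\C,Q)\big).
\]
It originates in Ranicki's hyperquadratic L-groups, see \cite{Ran}. For the integers its zeroth homotopy group is the $\Z/8$ which records the signature, and for group rings it is the difference between surgery obstructions and visible signatures \cite{W92}.

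Let $A$ be a ring spectrum with anti-involution. Dotto, Moi and Patchkoria \cite{DMP} identify the geometric fixed-points $\THR(A)^{\phi\Z/2}$ of its real topological Hochschild homology with the genuine $C_2$-spectrum
\[
A\otimes_{N^{C_2}_eA}N^{C_2}_e(A^{\phi\Z/2}),
\]
where $C_2$ is the Weyl group of the reflection. What remains of the cyclotomic structure is an equivalence between the underlying spectrum of this object and its own geometric fixed-points. Let us call a genuine $C_2$-spectrum $Z$ with an equivalence $Z^e\simeq Z^{\phi}$ a \emph{geometric cyclotomic spectrum}, write $\Cyc$ for the $\infty$-category of these, and set
\[
\tc(Z)=\eq\big(f,r\colon Z^{C_2}\rightrightarrows Z^e\big).
\]
Here $f$ is the forgetful map and $r$ is the canonical map to $Z^\phi\simeq Z^e$. The main theorem of \cite{DMP} says that $\tc(\THR(A)^{\phi\Z/2})$ is the geometric fixed-points spectrum of the real topological cyclic homology $\TCR(A;2)$, provided $A$ and $A^{\Z/2}$ are bounded below. The calculations made with this formula support a conjecture of Nikolaus, according to which the result is always normal L-theory.

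Our aim is to show that this phenomenon is not particular to L-theory. We call a functor from the $\infty$-category $\Catp$ of Poincar\'e $\infty$-categories to a stable $\infty$-category \emph{localising} if it sends Poincar\'e-Verdier sequences to fibre sequences. We call it a \emph{normal invariant} if it also vanishes on quadratic Poincar\'e structures. Every localising functor $E$ has a normal part $E^n$, defined in the same way as $\Lt^n$.

\begin{theoremA}\label{intro:univ}
There is a normal invariant $T\colon\Catp\to\Cyc$, whose value on the compact modules over a ring spectrum with anti-involution $A$ is $\THR(A)^{\phi\Z/2}$, and which is universal. That is, for every stable $\infty$-category $\E$, composition with $T$ is an equivalence
\[
\Fun^{ex}(\Cyc,\E)\stackrel{\simeq}{\longrightarrow}\Fun^{nor}(\Catp,\E)
\]
from exact functors to normal invariants. Moreover $T$ has a section, and it exhibits $\Cyc$ as the localisation of $\Catp$ at the Poincar\'e functors which it inverts.
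\end{theoremA}

In the language of \cite{BGT}, this computes the whole $\infty$-category of Poincar\'e motives modulo the motives of quadratic structures. It also shows that all of its objects and morphisms come from Poincar\'e $\infty$-categories. No hypothesis of connectivity, finiteness or completeness is needed.

Theorem \ref{intro:univ} is proved in \S\ref{sec:univ}. The key ingredient is an enlargement of $\Catp$ in which the bilinear form may be degenerate, but the linear part of $Q$ is given by pairing with a ``Wu class''. These \emph{Wu categories} include both the Poincar\'e $\infty$-categories and the geometric cyclotomic spectra, and each of them has an associated Poincar\'e $\infty$-category of normal objects. By gluing the Wu class to $\C$ as a new object, we connect every $(\C,Q)$ to the normal objects of $T(\C,Q)$ by three natural inclusions. Their Verdier quotients are quadratic or metabolic, and so invisible to normal invariants.

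In \S\ref{sec:class} we show that $\Cyc$ is self-dual, and deduce a complete list of the normal invariants which are finitary, that is, which preserve filtered colimits.

\begin{theoremA}\label{intro:class}
The functor $Z\mapsto\tc(Z\otimes T(-))$ is an equivalence from $\Cyc$ to the $\infty$-category of finitary normal invariants $\Catp\to\Sp$. Thus for every finitary localising functor $E\colon\Catp\to\Sp$ there is a unique geometric cyclotomic spectrum $Z_E$ with a natural fibre sequence
\[
E(\C,Q^q)\longrightarrow E(\C,Q)\longrightarrow\tc\big(Z_E\otimes T(\C,Q)\big).
\]
\end{theoremA}

In particular a transformation between finitary normal invariants is an equivalence as soon as it is one on a single Poincar\'e $\infty$-category (Corollary \ref{recognition}). Every localising functor depends quadratically on the Poincar\'e structure, and for a finitary one the cofibre of an assembly map depends only on the duality (Corollary \ref{formal}). We also compute the natural operations between $\THR^{\phi\Z/2}$ and normal L-theory (Corollary \ref{operations}).

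For L-theory the coefficients are the sphere, because L-theory is itself characterised by a universal property. This gives Nikolaus' conjecture, in \S\ref{sec:L}.

\begin{theoremA}\label{intro:L}
There is a natural equivalence $\Lt^n(\C,Q)\simeq\tc(T(\C,Q))$ for all Poincar\'e $\infty$-categories. If $A$ is a ring spectrum with anti-involution such that $A$ and $A^{\Z/2}$ are bounded below, then
\[
\Lt^n(A)\simeq\TCR(A;2)^{\phi\Z/2}.
\]
\end{theoremA}

\paragraph*{Relation to earlier work}\ \vspace{.25cm}\\
A proof of Theorem \ref{intro:L} has been announced by Harpaz, Nikolaus and Shah \cite{HNS}, and the priority for that statement is theirs. Their paper is cited as forthcoming in \cite{DMP} and again in \cite{IV}, and we use nothing from it. The idea of expressing $\THR^{\phi\Z/2}$ of a Poincar\'e $\infty$-category as the tensor square of its linear part also belongs to their programme. To our knowledge Theorems \ref{intro:univ} and \ref{intro:class} are new.

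For discrete rings, the homotopy groups of normal L-theory were identified by Weiss \cite{W85} with the twisted $Q$-groups of a universal chain bundle, and these are a chain-level form of the equaliser above. Weiss and Williams \cite{WW} treated the case of spaces. Our normal objects are modelled on the normal complexes of Ranicki and Weiss, and are constructed by modifying the category of pairings of \cite{I}.

There are three related results for stable $\infty$-categories without duality. Harpaz, Nikolaus and Saunier \cite{HNSa} characterise topological Hochschild homology with coefficients by a universal property, Ramzi, Sosnilo and Winges \cite{RSW} realise all localising motives by stable $\infty$-categories, and Efimov \cite{Ef} proves that the category of these motives is rigid. We do not use these results. In that setting we know of no explicit description of the category of motives comparable to Theorem \ref{intro:univ}.

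\tableofcontents

\section{Preliminaries}

\subsection{Poincar\'e categories}\label{sec:prelim}

From now on we say category for $\infty$-category. We write $\hom$ for mapping spectra, $\nat$ for spectra of natural transformations, $\Spf$ for the category of finite spectra, and $v^\vee$ for the dual of a finite spectrum $v$.

Let $\A$ be a small stable category. Exact functors $M\colon\A^{op}\to\Sp$ and $W\colon\A\to\Sp$ have a tensor product $M\otimes_\A W$. It preserves colimits in both variables, and satisfies $\hom(-,a)\otimes_\A W=W(a)$ and $M\otimes_\A\hom(a,-)=M(a)$. An exact functor $f\colon\A\to\A'$ induces a restriction $f^*$ and a left Kan extension $f_!$ on functors of either variance, and
\begin{equation}\label{adj}
f_!M\otimes_{\A'}W'\simeq M\otimes_\A f^*W',\qquad f^*M'\otimes_\A W\simeq M'\otimes_{\A'}f_!W.
\end{equation}

A \emph{hermitian category} is a pair $(\A,Q)$, where $Q\colon\A^{op}\to\Sp$ is reduced and $2$-excisive. The functor $Q$ has a symmetric bilinear part $B$, and a linear part $\Lambda$ which is the initial exact functor under $Q$. It vanishes if and only if $B$ and $\Lambda$ do. Hermitian categories and the pairs $(f,Q\to f^*Q')$ form a category $\Cath$. The forgetful functor to the category $\Catx$ of small stable categories is a cartesian and cocartesian fibration. The transport functors are $f^*$ and $f_!$, and both commute with the formation of $B$ and $\Lambda$ \cite[\S1.4]{I}. If $\widehat Q$ is the extension of $Q$ by filtered colimits to $\mathrm{Ind}(\A^{op})=\Fun^{ex}(\A,\Sp)$, then
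\begin{equation}\label{Kan}
(f_!Q)(a')\simeq\widehat Q\big(f^*\hom(a',-)\big).
\end{equation}

A hermitian category $(\C,Q)$ is \emph{Poincar\'e} if $B(x,y)\simeq\hom(x,Dy)$ for an equivalence $D\colon\C^{op}\to\C$. The morphisms of $\Catp$ are the hermitian functors which preserve the dualities. We often omit $Q$ from the notation. A Poincar\'e category is \emph{quadratic} if $\Lambda=0$. The quadratic categories form a coreflective subcategory of $\Catp$, with coreflection $q(\C,Q)=(\C,Q^q)$, where $Q^q(x)=B(x,x)_{hC_2}$.

Let $(\C',Q')$ be a Poincar\'e category, and $i\colon\C\subset\C'$ a full stable subcategory closed under retracts and under the duality, with Verdier quotient $p\colon\C'\to\C'/\C$. Then
\[
(\C,i^*Q')\longrightarrow(\C',Q')\longrightarrow(\C'/\C,p_!Q')
\]
is a sequence in $\Catp$, and the sequences of this form are the \emph{Poincar\'e-Verdier sequences} \cite[\S1.1]{II}. For an exact functor $M$ on $\C'$ of either variance there is a cofibre sequence
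\begin{equation}\label{recoll}
i_!i^*M\longrightarrow M\longrightarrow p^*p_!M.
\end{equation}
Suppose that $z\to z_k$ is a cofiltered system of maps from an object of $\C'$ to objects of $\C$, such that $\colim_k\hom(z_k,c)\to\hom(z,c)$ is an equivalence for every $c\in\C$. We call such a system an \emph{approximation} of $z$. By \eqref{recoll} the functor $p^*\hom(pz,-)$ is then the colimit of the functors $\hom(\fib(z\to z_k),-)$, so that \eqref{Kan} gives
\begin{equation}\label{quotient}
(p_!Q')(pz)\simeq\colim_kQ'\big(\fib(z\to z_k)\big).
\end{equation}

We call a Poincar\'e category \emph{metabolic} if it has a full stable subcategory $\mathcal L$ on which $Q$ vanishes, and which together with $D\mathcal L$ generates $\C$ as a stable subcategory. Since $\hom(\mathcal L,D\mathcal L)=0$ the two subcategories then form a semi-orthogonal decomposition, so that $\mathcal L$ is a Lagrangian in the sense of \cite[\S3.2]{II}.

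Finally, the inclusion $\Catp\to\Cath$ has a right adjoint, the category of pairings \cite[\S7.3]{I}. The objects of $\Pair(\A,Q)$ are the triples $z=(x,y,\beta)$ with $x,y\in\A$ and $\beta\in\Omega^\infty B(x,y)$. The projections $\pr_1$ to $\A$ and $\pr_2$ to $\A^{op}$ are exact, and
\begin{equation}\label{pair}
\begin{split}
\hom(z,z')&\simeq\hom(x,x')\times_{B(x,y')}\hom(y',y),\\
Q_{pair}(z)&=Q(x)\times_{B(x,x)}\hom(x,y),
\end{split}
\end{equation}
where the maps out of the mapping spectra pull back $\beta'$ and $\beta$. The duality exchanges $x$ and $y$, the linear part of $Q_{pair}$ is $\Lambda(x)$, and the counit is $\pr_1$. The Poincar\'e functor adjoint to a hermitian functor $f\colon\C\to\A$ sends $c$ to $(fc,fDc,\beta_c)$, where $\beta_c$ is the image of the canonical pairing between $c$ and $Dc$. We write $(x,0)$ and $(0,y)$ for the objects with one vanishing component. Every object lies in a fibre sequence $(0,y)\to z\to(x,0)$.

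\subsection{Normal invariants}

\begin{defn}
Let $\E$ be a stable category. A functor $E\colon\Catp\to\E$ is \emph{localising} if it sends Poincar\'e-Verdier sequences to fibre sequences. It is a \emph{normal invariant} if moreover it vanishes on quadratic categories. The \emph{normal part} of a localising functor is $E^n=\cof(Eq\to E)$.
\end{defn}

Our localising functors are the Verdier-localising functors of \cite{II}. We do not assume that they are invariant under idempotent completion.

\begin{lemma}\label{basic}\
\begin{enumerate}
\item A normal invariant vanishes on metabolic categories.
\item If $E$ is localising then $E^n$ is a normal invariant, and $\nat(E^n,F)\simeq\nat(E,F)$ for every normal invariant $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Hyperbolic categories are quadratic. A localising functor which vanishes on hyperbolic categories is bordism invariant, and vanishes on metabolic categories, by \cite[\S3.2 and \S3.5]{II}. This proves i).

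Restriction and left Kan extension preserve the condition $\Lambda=0$, so $q$ preserves Poincar\'e-Verdier sequences. Hence $E^n$ is localising, and it clearly vanishes on quadratic categories. Since $q$ is a colocalisation of $\Catp$, precomposition with $q$ is a colocalisation of the functor category. Therefore $\nat(Eq,F)\simeq\nat(Eq,Fq)=0$.
\end{proof}

\subsection{Geometric cyclotomic spectra}

Let $\Sp^{C_2}$ be the category of genuine $C_2$-spectra, and $e,\phi\colon\Sp^{C_2}\to\Sp$ the underlying spectrum and the geometric fixed-points.

\begin{defn}
The category $\Cyc$ of \emph{geometric cyclotomic spectra} is the equaliser of $e$ and $\phi$. We denote by $\nu\colon\Cyc\to\Sp^{C_2}$ the forgetful functor, and set $u=e\nu\simeq\phi\nu$.
\end{defn}

The functors $e$ and $\phi$ preserve colimits, are symmetric monoidal, and are jointly conservative. Thus $\Cyc$ is stable, presentable and symmetric monoidal, with unit the sphere $\Sph$, and $u$ is conservative and preserves colimits. As in any equaliser, the mapping spectra are
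\begin{equation}\label{homCyc}
\hom(Z,Z')\simeq\eq\big(\hom(\nu Z,\nu Z')\rightrightarrows\hom(uZ,uZ')\big).
\end{equation}
In particular $\hom(\Sph,Z)$ is the equaliser $\tc(Z)$ of the introduction, and it preserves colimits in $Z$.

A genuine $C_2$-spectrum is the same as a spectrum $Y$ with $C_2$-action, together with a spectrum $Y^\phi$ and a map $Y^\phi\to Y^{tC_2}$. An object of $\Cyc$ can therefore be described, in the style of \cite{NS}, as a spectrum with $C_2$-action $Y$ and a map of spectra $\varphi\colon Y\to Y^{tC_2}$. In these terms
\begin{equation}\label{homBorel}
\hom\big((Y,\varphi),(Y',\varphi')\big)\simeq\eq\big(\hom(Y,Y')^{hC_2}\rightrightarrows\hom(Y,Y'^{tC_2})\big),
\end{equation}
where the two maps send $g$ to $g^{tC_2}\varphi$ and to $\varphi'g$.

We also recall that $Z\mapsto\hom(N^{C_2}_e(-),Z)$ is an equivalence from $\Sp^{C_2}$ to the category of hermitian structures on $\Spf$ \cite[\S3.2]{I}. Under this equivalence $Q(\Sph)=Z^{C_2}$, $B(\Sph,\Sph)=Z^e$ and $\Lambda(\Sph)=Z^\phi$. The sphere corresponds to the universal Poincar\'e structure $Q^u$.

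\section{The universal normal invariant}\label{sec:univ}

This section is devoted to Theorem \ref{intro:univ}, with the exception of the comparison with $\THR$, which is Proposition \ref{rings}. We construct $T$ in \S\ref{sec:Wu} and its section in \S\ref{sec:nor}, and compare their composite with the identity in \S\ref{sec:exc}.

\subsection{Wu categories}\label{sec:Wu}

For a symmetric bilinear form over $\mathbb F_2$ the function $x\mapsto x\cdot x$ is linear, and a Wu class is an element $w$ such that $x\cdot x=x\cdot w$. A nonsingular form has a unique Wu class, whereas for a singular form it is additional structure. We imitate this. Given a hermitian category $(\A,Q)$ and an exact functor $W\colon\A\to\Sp$, we write $B\otimes W$ for the exact functor $x\mapsto B(x,-)\otimes_\A W$ on $\A^{op}$.

\begin{defn}
A \emph{Wu category} is a hermitian category $(\A,Q)$ with an exact functor $W\colon\A\to\Sp$ and an equivalence $B\otimes W\simeq\Lambda$.
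\end{defn}

To organise these in a category, let $\Lin^+$ and $\Lin^-$ be the categories of pairs $(\A,M)$, where $M$ is an exact functor to $\Sp$ on $\A$ and on $\A^{op}$ respectively. The morphisms are the pairs $(f,M\to f^*M')$. Both are cartesian and cocartesian over $\Catx$. The constructions $B\otimes W$ and $\Lambda$ are functors
\[
\Cath\times_{\Catx}\Lin^+\rightrightarrows\Lin^-
\]
over $\Catx$, and $\Catw$ is defined as their equaliser over $\Catx$.

\begin{example}\label{twoexamples}\
\begin{enumerate}
\item In a Poincar\'e category we have $B\otimes W\simeq W\circ D$, naturally for Poincar\'e functors. Hence every Poincar\'e category has a unique structure of Wu category, with $W=\Lambda\circ D$, and every Poincar\'e functor lifts uniquely. This defines a functor $\Catp\to\Catw$.
\item Let $\A=\Spf$ and let $W=\id$ be the inclusion in $\Sp$. An equivalence $B\otimes W\simeq\Lambda$ is then the same as an equivalence $B(\Sph,\Sph)\simeq\Lambda(\Sph)$. So the fibre of $\Catw\to\Lin^+$ over $(\Spf,\id)$ is $\Cyc$. We regard geometric cyclotomic spectra as Wu categories in this way.
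\end{enumerate}
\end{example}

The following construction adjoins an object which corepresents $W$.

\begin{prop}\label{glue}
There are functors $G\colon\Catw\to\Catw$ and $T\colon\Catw\to\Cyc$, and natural maps of Wu categories
\[
\A\stackrel{j}{\longrightarrow}G\A\stackrel{i}{\longleftarrow}T\A,
\]
with the following properties.
\begin{enumerate}
\item The functors $j$ and $i$ are fully faithful, with images closed under retracts. The functors $Q$ and $W$ of their sources are the restrictions of those of $G\A$.
\item The functor $Q$ of $G\A$ is left Kan extended along $j$, and its functor $W$ is left Kan extended along $i$.
\item The hermitian structure of $T\A$ is $v\mapsto\widehat Q(v^\vee\otimes W)$, and $uT\A\simeq\Lambda\otimes_\A W$.
\item The restriction of $T$ to $\Cyc$ is equivalent to the identity.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\A_W$ be the stable category of triples $(v,a,\gamma\colon v\to W(a))$, with $v\in\Spf$ and $a\in\A$. Set $i(v)=(v,0,0)$ and $j(a)=(0,\Sigma a,0)$. These functors are fully faithful, and their images are the kernels of the two projections, hence closed under retracts. The functor $W_G=\hom(i\Sph,-)$ satisfies
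\[
W_G\simeq i_!(\id),\qquad i^*W_G\simeq\id,\qquad j^*W_G\simeq W.
\]
We thus have a cospan $(\A,W)\to(\A_W,W_G)\leftarrow(\Spf,\id)$ in $\Lin^+$, which is functorial in $(\A,W)$.

We give $\A_W$ the hermitian structure $Q_G=j_!Q$, and $\Spf$ the structure $i^*Q_G$. These are a cocartesian and a cartesian lift in $\Cath$, so they are functorial as well. Their linear parts form respectively a cocartesian and a cartesian edge of $\Lin^-$. The same holds for the functors $B\otimes W$, since by \eqref{adj}
\[
B_G\otimes W_G\simeq j_!(B\otimes j^*W_G)\simeq j_!(B\otimes W),\qquad i^*(B_G\otimes W_G)\simeq(i^*B_G)\otimes\id.
\]
The equivalence $B\otimes W\simeq\Lambda$ can therefore be transported, uniquely and functorially, first along $j$ and then back along $i$. This defines the Wu categories $G\A$ and $T\A$, and the latter lies in $\Cyc$ by Example \ref{twoexamples}. Properties i) and ii) hold by construction. Property iii) follows from \eqref{Kan}, and from $(j_!\Lambda)(i\Sph)\simeq\Lambda\otimes_\A j^*W_G$.

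For iv) suppose that $(\A,W)=(\Spf,\id)$. Then $j$ has the left adjoint $\ell(v,a,\gamma)=\fib(\gamma)$, and $\ell j\simeq\id\simeq\ell i$. The functor $\ell$ is a retraction of $j$ in $\Lin^+$ which does not depend on $Q$. As the lifts of $j$ used above are cocartesian, it lifts naturally to a retraction $G\A\to\A$ in $\Catw$, and $j_!Q\simeq\ell^*Q$. The composite $T\A\to G\A\to\A$ is then an equivalence in $\Cyc$.
\end{proof}

\begin{prop}\label{Tnormal}
The functor $T\colon\Catp\to\Cyc$ is a normal invariant. It preserves filtered colimits and colimits indexed by spaces.
\end{prop}

\begin{proof}
It suffices to prove this for $uT(\C)=\Lambda\otimes_\C W$, where $W=\Lambda\circ D$. This spectrum vanishes if $\C$ is quadratic. In a Poincar\'e-Verdier sequence $\C\to\C'\to\C'/\C$, the functors $\Lambda$ and $W$ of the outer terms are obtained from $\Lambda'$ and $W'$ by applying $i^*$ and $p_!$. Tensoring \eqref{recoll} for $\Lambda'$ with $W'$, and using \eqref{adj}, gives the required fibre sequence
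\[
i^*\Lambda'\otimes_\C i^*W'\longrightarrow\Lambda'\otimes_{\C'}W'\longrightarrow p_!\Lambda'\otimes_{\C'/\C}p_!W'.
\]

Let $\C$ be the colimit of a diagram $(\C_k)$ in $\Catp$, with structure functors $f_k$. The colimit is formed on underlying categories, and $\Lambda=\colim_kf_{k!}\Lambda_k$ \cite[\S6.1]{I}. The same formula holds for $W$, and
\[
\Lambda\otimes_\C W\simeq\colim_k\Lambda_k\otimes_{\C_k}f_k^*W.
\]
If the indexing category is a space, the $W_k$ define an object of $\lim_k\Fun^{ex}(\C_k,\Sp)=\Fun^{ex}(\C,\Sp)$. This object is $W$, so $f_k^*W\simeq W_k$. If the indexing category is filtered, $f_k^*W$ is the colimit over $k\to l$ of the restrictions of the $W_l$, and the double colimit can be computed on the diagonal. In both cases we obtain $\colim_k\Lambda_k\otimes_{\C_k}W_k$.
\end{proof}

\subsection{The Poincar\'e category of normal objects}\label{sec:nor}

Let $\A$ be a Wu category. For an object $z=(x,y,\beta)$ of $\Pair(\A,Q)$, the pairing $\beta$ is a map $\hom(-,y)\to B(x,-)$. Tensoring it with $W$ gives a map
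\[
\beta_*\colon W(y)\longrightarrow(B\otimes W)(x)\simeq\Lambda(x),
\]
which is a natural transformation between exact functors on $\Pair(\A,Q)^{op}$.

\begin{defn}
The category $\Nor(\A)$ is $\Pair(\A,Q)$ equipped with the hermitian structure defined by the pullback
\[
\xymatrix{
Q_{nor}(z)\ar[r]\ar[d]&W(y)\ar[d]^{\beta_*}\\
Q_{pair}(z)\ar[r]&\Lambda(x)\rlap{\ .}
}
\]
\end{defn}

The structure $Q_{nor}$ has the same bilinear part as $Q_{pair}$. It is therefore Poincar\'e, with the same duality, and its linear part is $W(y)$. From \eqref{pair} we read off that
\begin{equation}\label{pieces}
Q_{nor}(0,y)\simeq W(y),\qquad Q_{nor}(x,0)\simeq\fib\big(Q(x)\to B(x,x)\oplus\Lambda(x)\big).
\end{equation}

\begin{rem}
A Poincar\'e object of $\Nor(\A)$ amounts to an object $x$ with a possibly singular form $q\in\Omega^\infty Q(x)$, a point $w\in\Omega^\infty W(x)$, and a homotopy between the linear part of $q$ and the pairing with $w$. These are the normal complexes of \cite{Ran,W85} in the present setting.
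\end{rem}

\begin{lemma}\label{adjoint}
The construction $\Nor$ is right adjoint to $\Catp\to\Catw$. The unit sends $c$ to $(c,Dc,\beta_c)$. The counit is given by $\pr_1$, by the map $\beta_*$ on linear parts, and by the identification of the functor $W$ of $\Nor(\A)$ with $\pr_1^*W$.
\end{lemma}

\begin{proof}
Let $\C$ be a Poincar\'e category. Both $\Map_{\Catw}(\C,\A)$ and $\Map_{\Catp}(\C,\Nor(\A))$ map to
\[
\Map_{\Cath}(\C,\A)\simeq\Map_{\Catp}(\C,\Pair(\A,Q)).
\]
We compare their fibres over a hermitian functor $f$, with induced map $\eta\colon\Lambda_\C\to f^*\Lambda$.

A point of the first fibre is a map $\theta\colon W_\C\to f^*W$, with a homotopy between $\eta$ and the map which $\theta$ induces on $B\otimes W$. At an object $c$ this induced map is
\[
\Lambda_\C(c)\simeq W_\C(Dc)\stackrel{\theta}{\longrightarrow}W(fDc)\xrightarrow{(\beta_c)_*}\Lambda(fc).
\]
The first fibre is thus the space of natural lifts of $\eta$ along $(\beta_c)_*$. By the definition of $Q_{nor}$, the second fibre is the space of natural lifts of $Q_\C(c)\to\Lambda(fc)$ along $(\beta_c)_*$. The source and target of $(\beta_c)_*$ are exact in $c$, and $\Lambda_\C$ is the initial exact functor under $Q_\C$, so the two spaces agree. The identification is natural in $\C$, and applied to the identities it gives the stated unit and counit.
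\end{proof}

\begin{lemma}\label{counit}
For every Wu category $\A$, the counit induces an equivalence $T\Nor(\A)\to T\A$.
\end{lemma}

\begin{proof}
After applying the conservative functor $u$, the map is the composite
\[
\pr_2^*W\otimes_{\Pair}\pr_1^*W\xrightarrow{\beta_*\otimes\id}\pr_1^*\Lambda\otimes_{\Pair}\pr_1^*W\longrightarrow\Lambda\otimes_\A W.
\]
The functor $\pr_1$ has the fully faithful right adjoint $x\mapsto(x,0)$. It is therefore a localisation, so $\pr_{1!}\pr_1^*\simeq\id$ and the second map is an equivalence by \eqref{adj}.

For the first map, note that $\beta_*\colon\pr_2^*W'\to\pr_1^*(B\otimes W')$ is defined for every exact $W'$ and preserves filtered colimits in $W'$. If $W'=\hom(a,-)$ its fibre is represented by $(0,a)$, by \eqref{pair}. The tensor product of this fibre with $\pr_1^*W$ is $W(\pr_1(0,a))=0$. Since $W$ is a filtered colimit of corepresentable functors, the first map has trivial fibre.
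\end{proof}

\subsection{Excision and the universal property}\label{sec:exc}

Let us fix a normal invariant $E$. We show that it inverts the unit of the adjunction, and the functors induced by $j$ and $i$.

\begin{lemma}\label{unit}
For every Poincar\'e category $\C$ the map $E(\C)\to E(\Nor(\C))$ is an equivalence.
\end{lemma}

\begin{proof}
By \eqref{pair}, mapping from $z=(x,y,\beta)$ into the image of $c$ gives
\[
\hom\big(z,(c,Dc,\beta_c)\big)\simeq\hom(Dc,y)\simeq\hom(Dy,c).
\]
So the unit is fully faithful, and it has the left adjoint $z\mapsto Dy$. Its image consists of the objects for which $\beta\colon x\to Dy$ is an equivalence, and is closed under retracts. On such objects the maps $\hom(x,y)\to B(x,x)$ and $\beta_*$ are equivalences, so that $Q_{nor}$ restricts to $Q$. Hence the unit is the first map of a Poincar\'e-Verdier sequence.

The map $z\to(Dy,y,\beta_{Dy})$ is an approximation of $z$, and it is the identity on the second component. The linear part $W(y)$ of $Q_{nor}$ therefore vanishes on its fibre. By \eqref{quotient}, applied to the linear part, the Verdier quotient is quadratic, and $E$ vanishes on it.
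\end{proof}

\begin{prop}\label{excision}
Let $f\colon\A\to\A'$ be a map of Wu categories which is fully faithful, with image closed under retracts, and such that $Q\simeq f^*Q'$ and $W\simeq f^*W'$. Suppose that either $f_!W\simeq W'$ or $f_!Q\simeq Q'$. Then $E(\Nor(\A))\to E(\Nor(\A'))$ is an equivalence.
\end{prop}

\begin{proof}
We regard $f$ as an inclusion. By \eqref{pair} and the definition of $Q_{nor}$, the category $\Nor(\A)$ is the full subcategory of $\Nor(\A')$ on the objects with both components in $\A$, with the restricted Poincar\'e structure. It is closed under retracts. Let $\overline Q$ be the Poincar\'e structure of the Verdier quotient. By Lemma \ref{basic} it suffices to show that this quotient is metabolic.

The objects $(x,0)$ and the objects $(0,y)$ form two classes which are exchanged by the duality and which together generate. It is enough to show that $\overline Q$ vanishes on the image of one of them. Indeed each class is closed under sums, so the bilinear and linear parts of $\overline Q$ then vanish on it, and hence also on the stable subcategory which it generates.

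Suppose first that $f_!W\simeq W'$. Given $y\in\A'$, let $y_k\to y$ range over the filtered category $\A_{/y}$. For $z'=(x',y',\beta')$ in $\Nor(\A)$ we have
\[
\hom((0,y),z')\simeq\hom(y',y)\simeq\colim_k\hom(y',y_k)\simeq\colim_k\hom((0,y_k),z').
\]
So the maps $(0,y)\to(0,y_k)$ form an approximation. Their fibres are the objects $(0,\cof(y_k\to y))$. By \eqref{quotient} and \eqref{pieces},
\[
\overline Q(0,y)\simeq\cof\big(\colim_kW(y_k)\to W'(y)\big)\simeq\cof\big((f_!W)(y)\to W'(y)\big)=0.
\]

Now suppose that $f_!Q\simeq Q'$. Given $x\in\A'$, let $x\to x_k$ range over the cofiltered category $\A_{x/}$. The bilinear part $B'$ is left Kan extended from $\A$, so $B'(x,y')\simeq\colim_kB(x_k,y')$ for $y'\in\A$. Thus for $z'$ in $\Nor(\A)$
\begin{align*}
\hom((x,0),z')&\simeq\fib\big(\hom(x,x')\to B'(x,y')\big)\\
&\simeq\colim_k\fib\big(\hom(x_k,x')\to B(x_k,y')\big)\simeq\colim_k\hom((x_k,0),z'),
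\end{align*}
and the maps $(x,0)\to(x_k,0)$ form an approximation. Put $t_k=\fib(x\to x_k)$. By \eqref{quotient} and \eqref{pieces},
\[
\overline Q(x,0)\simeq\fib\big(\colim_kQ'(t_k)\to\colim_kB'(t_k,t_k)\oplus\colim_k\Lambda'(t_k)\big).
\]
Let $p\colon\A'\to\A'/\A$ be the projection. The three colimits are the values at $px$ of $p_!Q'$, of its bilinear part and of its linear part. They vanish, because $pf=0$ and so $p_!Q'\simeq(pf)_!Q=0$.
\end{proof}

\begin{theorem}\label{universal}
Let $P\colon\Cyc\to\Catp$ be the restriction of $\Nor$. Then $TP\simeq\id$, and every normal invariant inverts the natural maps
\begin{equation}\label{zigzag}
\C\longrightarrow\Nor(\C)\xrightarrow{\Nor(j)}\Nor(G\C)\xleftarrow{\Nor(i)}PT(\C).
\end{equation}
Consequently $T$ exhibits $\Cyc$ as the localisation of $\Catp$ at the maps inverted by $T$, and for every stable category $\E$ the functors
\[
T^*\colon\Fun^{ex}(\Cyc,\E)\rightleftarrows\Fun^{nor}(\Catp,\E)\colon P^*
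\]
are inverse equivalences. They match the finitary functors on both sides.
\end{theorem}

\begin{proof}
The equivalence $TP\simeq\id$ is given by Lemma \ref{counit} and Proposition \ref{glue} iv). The first map of \eqref{zigzag} is inverted by Lemma \ref{unit}. Proposition \ref{excision} applies to the other two, by Proposition \ref{glue} i) and ii).

In particular $T$ inverts these maps, by Proposition \ref{Tnormal}. It follows that for any category $\mathcal X$, the functors $T^*$ and $P^*$ are inverse equivalences between $\Fun(\Cyc,\mathcal X)$ and the functors $\Catp\to\mathcal X$ which invert the $T$-equivalences. This is the claim about the localisation. It also follows that every normal invariant $E$ satisfies $E\simeq EPT$, naturally in $E$.

If $F$ is exact then $FT$ is a normal invariant. Conversely, we must show that $EP$ is exact for every normal invariant $E$. It is reduced, since $EP(0)\simeq EPT(0)\simeq E(0)=0$. Given a map $Z\to Z'$ in $\Cyc$, form the pullback square
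\[
\xymatrix{
\mathcal R\ar[r]\ar[d]&\Met(PZ')\ar[d]\\
PZ\ar[r]&PZ'
}
\]
in $\Catp$. Here $\Met(PZ')$ is the category of arrows of $PZ'$ with its metabolic Poincar\'e structure, and the right vertical map takes the target. Both vertical maps are split Poincar\'e-Verdier projections, with the same kernel \cite[\S1.2]{II}. Every normal invariant therefore sends this square to a cartesian square whose upper right corner is zero. Applying $T$, we obtain the fibre sequence of the given map $Z\to Z'$. Applying $EP$ to this fibre sequence is the same as applying $E$ to the square, and so gives a fibre sequence. Hence $EP$ is exact.

For the last claim it suffices that $T$ and $P$ preserve filtered colimits. For $T$ this is Proposition \ref{Tnormal}. The objects of $PZ$ are given by points of $\Omega^\infty B(x,y)$ with $x$ and $y$ finite spectra. Its mapping spectra and its Poincar\'e structure are finite limits of values of $Q$, $B$ and $\Lambda$, and of spectra which do not depend on $Z$. All of these commute with filtered colimits in $Z$.
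\end{proof}

\section{The classification of normal invariants}\label{sec:class}

By Theorem \ref{universal}, the finitary normal invariants with values in spectra form the category $\Fun^L(\Cyc,\Sp)$ of colimit-preserving functors. We determine this category in \S\ref{sec:dual}, and draw some consequences in \S\ref{sec:cons}.

\subsection{Self-duality}\label{sec:dual}

We denote the right adjoints of $e$, $\phi$, $\nu$ and $u$ by a lower star. The functors $e_*$ and $\phi_*$ preserve colimits, since they are given by coinduction and by tensoring with $\widetilde{EC_2}$. The equivalence $e\nu\simeq\phi\nu$ gives $\nu_*e_*\simeq u_*\simeq\nu_*\phi_*$.

\begin{lemma}\label{continuous}
The functors $u_*$ and $\nu_*$ preserve colimits. The object $u_*M$ is the spectrum $C_{2+}\otimes M$ with $\varphi=0$.
\end{lemma}

\begin{proof}
The Tate construction of $C_{2+}\otimes M$ vanishes. By \eqref{homBorel} the spectrum of maps from $Z$ to $(C_{2+}\otimes M,0)$ is therefore $\hom(uZ,M)$. This identifies $u_*$, and shows that it preserves colimits.

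Let $Y$ be a genuine $C_2$-spectrum. Again by \eqref{homBorel},
\[
\hom\big(Z,(Y^e,0)\big)\simeq\fib\big(\hom(Z^e,Y^e)^{hC_2}\to\hom(Z^e,(Y^e)^{tC_2})\big),
\]
where the map sends $g$ to $g^{tC_2}\varphi$. This fibre is also the spectrum of genuine maps from $\nu Z$ to $EC_{2+}\otimes Y$, because the target has trivial geometric fixed-points. Hence $\nu_*(EC_{2+}\otimes Y)\simeq(Y^e,0)$. Applying $u\nu_*$ to the isotropy separation sequence $EC_{2+}\otimes Y\to Y\to\phi_*Y^\phi$ now gives a natural fibre sequence
\[
Y^e\longrightarrow u\nu_*Y\longrightarrow Y^\phi\oplus Y^\phi.
\]
So $u\nu_*$ preserves colimits, and then so does $\nu_*$.
\end{proof}

We write $\mathbb I=u_*\Sph$. A geometric cyclotomic spectrum whose underlying $C_2$-action is induced from a spectrum $M$ is equivalent to $u_*M$, since its map $\varphi$ has zero target. In particular $Z\otimes\mathbb I\simeq u_*uZ$, and
\begin{equation}\label{tcI}
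\tc(Z\otimes\mathbb I)\simeq\hom(\Sph,u_*uZ)\simeq uZ.
\end{equation}

\begin{theorem}\label{selfdual}
The functor $\Theta\colon\Cyc\to\Fun^L(\Cyc,\Sp)$ which sends $Z$ to $\tc(Z\otimes-)$ is an equivalence.
\end{theorem}

\begin{proof}
The compact objects of $\Sp^{C_2}$ generate it and coincide with the dualisable objects. Hence $Y\mapsto(Y\otimes-)^{C_2}$ is an equivalence $\Sp^{C_2}\simeq\Fun^L(\Sp^{C_2},\Sp)$. We have
\[
(Y\otimes e_*M)^{C_2}\simeq Y^e\otimes M,\qquad(Y\otimes\phi_*M)^{C_2}\simeq Y^\phi\otimes M,
\]
so under this equivalence $e$ and $\phi$ correspond to precomposition with $e_*$ and $\phi_*$. We can therefore regard $\Cyc$ as the equaliser of
\[
(-)\circ e_*,\ (-)\circ\phi_*\colon\Fun^L(\Sp^{C_2},\Sp)\rightrightarrows\Fun^L(\Sp,\Sp).
\]
By Lemma \ref{continuous} and the equivalences $\nu_*e_*\simeq u_*\simeq\nu_*\phi_*$, precomposition with $\nu_*$ and $u_*$ defines a functor
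\[
\Psi\colon\Fun^L(\Cyc,\Sp)\longrightarrow\Cyc.
\]

The two components of $\Psi$ have right adjoints, given by precomposition with $\nu$ and $u$. By the formula for mapping spectra in an equaliser, $\Psi$ then has a right adjoint. It sends $Z$ to the functor
\[
X\longmapsto\eq\big((\nu Z\otimes\nu X)^{C_2}\rightrightarrows uZ\otimes uX\big),
\]
where the two maps are induced by the units $\id\to e_*e$ and $\id\to\phi_*\phi$. These are the maps $f$ and $r$ of $Z\otimes X$, so the right adjoint is $\Theta$.

The unit of this adjunction at a functor $F$ is obtained by applying $F$ to the natural map
\[
X\longrightarrow\eq\big(\nu_*\nu X\rightrightarrows u_*uX\big),
\]
which is an equivalence by \eqref{homCyc}. Thus $\Psi$ is fully faithful. Its right adjoint $\Theta$ is conservative, because $\Theta(Z)(\mathbb I)\simeq uZ$ by \eqref{tcI}. The two functors are therefore inverse equivalences.
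\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:class}]
The first statement is the combination of Theorems \ref{universal} and \ref{selfdual}. If $E$ is finitary and localising, then $E^n$ is a normal invariant by Lemma \ref{basic}, and it is finitary because $q$ preserves colimits. We let $Z_E$ be the corresponding object of $\Cyc$.
\end{proof}

\subsection{Some consequences}\label{sec:cons}

The coefficients of an invariant can be found by evaluating it on one example. Let $\mathcal H$ be the category $\Spf\times(\Spf)^{op}$ with the Poincar\'e structure
\[
Q(x,y)=\hom(x,y)\oplus x^\vee\oplus y.
\]
Its duality exchanges the two factors.

\begin{cor}\label{recognition}
If $E\colon\Catp\to\Sp$ is a finitary normal invariant, the underlying spectrum of $Z_E$ is $E(\mathcal H)$. A natural transformation between two such invariants is an equivalence if and only if it is an equivalence on $\mathcal H$.
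\end{cor}

\begin{proof}
The functor $W$ of $\mathcal H$ is corepresented by $n=(\Sph,\Sph)$. The underlying spectrum of $T(\mathcal H)$ is thus $B(n,n)=\Sph\oplus\Sph$, with the action which permutes the summands. So $T(\mathcal H)\simeq\mathbb I$, and $E(\mathcal H)\simeq uZ_E$ by \eqref{tcI}. The second claim follows since $u$ is conservative.
\end{proof}

\begin{cor}\label{formal}
Let $E\colon\Catp\to\Sp$ be localising.
\begin{enumerate}
\item The functor $E^n$ is invariant under idempotent completion.
\item On the category of Poincar\'e structures on $\C$ with a fixed duality, the functor $Q\mapsto E(\C,Q)$ is $2$-excisive.
\item Suppose that $E$ is finitary, and let $(\C,Q)$ be the colimit of a diagram $(\C_k,Q_k)$ indexed by a space. Then the square of assembly maps
\[
\xymatrix{
\colim_kE(\C_k,Q_k^q)\ar[r]\ar[d]&E(\C,Q^q)\ar[d]\\
\colim_kE(\C_k,Q_k)\ar[r]&E(\C,Q)
}
\]
is cartesian.
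\end{enumerate}
\end{cor}

\begin{proof}
By Theorem \ref{universal} we can write $E^n=FT$ with $F$ exact. The spectrum $uT=\Lambda\otimes_\C(\Lambda\circ D)$ does not change under idempotent completion, which proves i).

The Poincar\'e structures with duality $D$ are the exact functors $\Lambda$ equipped with a map to $x\mapsto B(x,x)^{tC_2}$ \cite[\S1.3]{I}, and their pushouts are computed on $\Lambda$. The functor $uT$ is the diagonal of a functor of two such variables which is exact in each. It is therefore $2$-excisive, and so are $T$ and $FT$. This proves ii), since $E(\C,Q^q)$ does not depend on $Q$.

In iii) the functor $F$ preserves all colimits, and $T$ preserves the given colimit by Proposition \ref{Tnormal}. So the map on vertical cofibres is an equivalence.
\end{proof}

For L-theory, with the visible structures of group rings and of spaces, statements of the form iii) are due to Weiss \cite{W92} and to Weiss and Williams \cite{WW}.

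\section{Normal L-theory and real topological cyclic homology}\label{sec:L}

\subsection{The coefficients of L-theory}

We use two results about L-theory. It is a localising functor which vanishes on hyperbolic categories, and it is initial among such functors under the suspension spectrum of the space of Poincar\'e objects \cite[\S4.2 and \S4.4]{II}. That space is corepresented by $(\Spf,Q^u)$ \cite[\S4.1]{I}. Hence, for every localising functor $E\colon\Catp\to\Sp$ which vanishes on hyperbolic categories,
\begin{equation}\label{Luniv}
\nat(\Lt,E)\simeq E(\Spf,Q^u).
\end{equation}

\begin{theorem}\label{Nikolaus}
The transformation $\Lt\to\tc\circ T$ which corresponds to the unit of $\tc(\Sph)$ induces an equivalence $\Lt^n\simeq\tc\circ T$.
\end{theorem}

\begin{proof}
As a Wu category, $(\Spf,Q^u)$ is the unit $\Sph$ of $\Cyc$. Thus $T(\Spf,Q^u)\simeq\Sph$ by Proposition \ref{glue} iv). Let $F\colon\Cyc\to\Sp$ be exact. By Theorem \ref{universal}, Lemma \ref{basic} and \eqref{Luniv},
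\[
\nat(\Lt^nP,F)\simeq\nat(\Lt^n,FT)\simeq\nat(\Lt,FT)\simeq F(\Sph),
\]
naturally in $F$. By the Yoneda lemma for exact functors, $F(\Sph)$ is also $\nat(\hom(\Sph,-),F)$, and the identity of $\hom(\Sph,-)$ corresponds to the unit. So $\Lt^nP\simeq\hom(\Sph,-)=\tc$, and $\Lt^n\simeq\Lt^nPT\simeq\tc\circ T$.
\end{proof}

\begin{example}
Let $\A$ be a Wu category. The quadratic structure on $\Nor(\A)$ vanishes on the objects $(0,y)$, so it is metabolic and has trivial L-theory. By Lemma \ref{counit} we find that $\Lt(\Nor(\A))\simeq\tc(T\A)$. In particular the equaliser $\tc(Z)$ of every geometric cyclotomic spectrum is the L-spectrum of the category $PZ$, which is generated by the two objects $(\Sph,0)$ and $(0,\Sph)$.
\end{example}

The classification also determines the natural transformations between normal invariants. Let $\mathbb RP^\infty_{-1}$ denote the fibre of the transfer $\Sph_{hC_2}\to\Sph$.

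\begin{cor}\label{operations}
The spectra of natural transformations between $\Lt^n$ and the underlying spectrum $uT$ of $T$ are
\begin{align*}
\nat(\Lt^n,\Lt^n)&\simeq\Sph\oplus\mathbb RP^\infty_{-1},&\nat(\Lt^n,uT)&\simeq\Sph,\\
\nat(uT,\Lt^n)&\simeq\fib\big(\Sph\xrightarrow{\Delta}\Sph^\wedge_2\oplus\Sph^\wedge_2\big),&\nat(uT,uT)&\simeq\Sph\oplus\Sph.
\end{align*}
\end{cor}

\begin{proof}
By Theorem \ref{Nikolaus} and \eqref{tcI}, the invariants $\Lt^n$ and $uT$ have coefficients $\Sph$ and $\mathbb I$. By Theorem \ref{intro:class} we must compute the mapping spectra between these two objects. The spectrum $\tc(\Sph)$ is computed in \cite[\S3.1]{DMP}. The two spectra on the right are given by $\hom(Z,\mathbb I)\simeq\hom(uZ,\Sph)$. Finally, by \eqref{homBorel} the spectrum $\hom(\mathbb I,\Sph)$ is the fibre of the diagonal map $\Sph\to\Sph^{tC_2}\oplus\Sph^{tC_2}$, and $\Sph^{tC_2}\simeq\Sph^\wedge_2$ by Lin's theorem \cite{Lin}.
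\end{proof}

The spectra with source $\Lt^n$ can also be read off from \eqref{Luniv}. The other two need the classification.

\subsection{Ring spectra with anti-involution}

Let $A$ be a ring spectrum with anti-involution in the sense of \cite[\S1.2]{DMP}. Its genuine $C_2$-spectrum is a module over the norm $N^{C_2}_eA$. The category $\Mod^\omega_A$ of compact modules has the Poincar\'e structure
\[
Q_A(x)=\hom_{N^{C_2}_eA}(N^{C_2}_ex,A),
\]
see \cite[\S3.2]{I}. Its bilinear part is $\hom_{A\otimes A}(x\otimes y,A)$, and its linear part is $\hom_A(x,A^{\phi\Z/2})$, for the Frobenius module structure on $A^{\phi\Z/2}$. By definition $\Lt^n(A)=\Lt^n(\Mod^\omega_A,Q_A)$.

\begin{prop}\label{rings}
There is an equivalence of geometric cyclotomic spectra
\[
T(\Mod^\omega_A,Q_A)\simeq\THR(A)^{\phi\Z/2}.
\]
\end{prop}

\begin{proof}
We use the anti-involution to pass between left and right modules. Exact functors $\Mod^\omega_A\to\Sp$ are given by tensoring with a module $M$, and $\hom(x,-)$ corresponds to the dual of $x$. For compact $x$ the norm of the dual of $x$ is the dual of the norm of $x$, and the norm preserves filtered colimits. Therefore
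\[
\widehat Q_A(M)\simeq\big(A\otimes_{N^{C_2}_eA}N^{C_2}_eM\big)^{C_2}.
\]
The functor $W=\Lambda\circ D$ corresponds to the module $M=A^{\phi\Z/2}$. By Proposition \ref{glue} iii), the genuine $C_2$-spectrum of $T(\Mod^\omega_A,Q_A)$ is then
\[
A\otimes_{N^{C_2}_eA}N^{C_2}_e(A^{\phi\Z/2}),
\]
which is $\THR(A)^{\phi\Z/2}$ by \cite[\S1.2]{DMP}.

For a general module $M$, the geometric fixed-points of $A\otimes_{N^{C_2}_eA}N^{C_2}_eM$ are $A^{\phi\Z/2}\otimes_AM$. The equivalence $B\otimes W\simeq\Lambda$ is the canonical equivalence
\[
A\otimes_{A\otimes A}(A^{\phi\Z/2}\otimes M)\simeq A^{\phi\Z/2}\otimes_AM.
\]
For $M=A^{\phi\Z/2}$ this is the description of the residual cyclotomic structure given in \cite[\S2.2]{DMP}. The order of the two tensor factors is immaterial. Indeed the generator of $C_2$ acts on every genuine $C_2$-spectrum, by the given involution on the underlying spectrum and by the identity on the geometric fixed-points, and so provides an equivalence between the two conventions.
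\end{proof}

\begin{proof}[Proof of Theorems \ref{intro:univ} and \ref{intro:L}]
Theorem \ref{intro:univ} consists of Proposition \ref{Tnormal}, Theorem \ref{universal} and Proposition \ref{rings}. The first part of Theorem \ref{intro:L} is Theorem \ref{Nikolaus}. Together with Proposition \ref{rings} it gives $\Lt^n(A)\simeq\tc(\THR(A)^{\phi\Z/2})$ for every $A$. If $A$ and $A^{\Z/2}$ are bounded below, the right-hand side is $\TCR(A;2)^{\phi\Z/2}$ by \cite[Theorem A]{DMP}.
\end{proof}

\begin{rem}
Bounded below hypotheses enter only through the last citation, and we make no claim about $\TCR$ without them. By Theorem \ref{intro:L}, the calculations of \cite[Theorem E]{DMP} for perfect $\mathbb F_2$-algebras, and for $2$-torsion free rings with perfect reduction modulo $2$, are calculations of normal L-theory. By Theorem \ref{intro:class}, every other finitary normal invariant of these rings is obtained by tensoring the same geometric cyclotomic spectra with its coefficients before taking the equaliser.
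\end{rem}

\end{document}
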